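\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\pr}{pr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\g}{\mathfrak{g}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
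\numberwithin{equation}{section}

\title{Vanishing cycles, osculating conics, and an effective Oppenheim conjecture for function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Oppenheim's conjecture with a polynomial rate for ternary quadratic forms over $\F_q((1/t))$, when $q$ exceeds an absolute constant and the characteristic is at least $5$. The exponent is explicit. For forms satisfying a Diophantine condition we also count the small values, with a power-saving error term. The proof uses no dynamics. It rests on the \'etale cohomology of the variety of solutions, and on a classification of the large families of points at which that variety is degenerate.
\end{abstract}

\section{Introduction}

Let $Q$ be a nondegenerate indefinite real quadratic form in at least three variables which is not proportional to a rational form. Oppenheim's conjecture, proved by Margulis \cite{margulis}, says that $Q$ takes arbitrarily small values on nonzero integer vectors. The essential case is that of three variables. Margulis's proof does not say how far one must search to find a value of a given size. A volume computation suggests that for a typical ternary form, the vectors of norm at most $X$ should produce a value of size about $X^{-1}$.

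The same questions make sense with $\mathbb{Z} \subset \mathbb{R}$ replaced by $\F_q[t] \subset K_\infty = \F_q((1/t))$. We measure elements of $K_\infty$ by their degree in $t$, and vectors or matrices by the largest degree of an entry. The analogue of an indefinite form is a form $Q(x) = x \cdot Ax$ which is isotropic over $K_\infty$; here $A$ is an invertible symmetric matrix. Any rate must take into account how close $Q$ is to a rational form. For nonzero vectors $a,b$ in the same space, put
$$\prox(a,b) = \deg a + \deg b - \deg (a \wedge b),$$
so that $q^{-\prox(a,b)}$ is their projective distance. We regard a symmetric $3\times 3$ matrix as a vector with six entries, and define
$$H_Q(n) = \min \{ \deg A_0 \; : \; 0 \neq A_0 \in M_3(\F_q[t]) \mbox{ symmetric}, \ \prox(A,A_0) \geq n \}.$$
This tends to infinity with $n$ exactly when $Q$ is not proportional to a rational form.

\begin{prob} \label{prob:main}
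Is there a constant $\theta>0$ such that, for every isotropic ternary form $Q$ and every $n$, some nonzero $x \in \F_q[t]^3$ of degree at most $n + O(1)$ has $\deg Q(x) \leq -\theta H_Q(n) + O(1)$?
\end{prob}

Over the real numbers there has been a great deal of work on this problem. In five or more variables, Buterus, G\"otze, Hille and Margulis \cite{bghm} obtained polynomial bounds. For ternary forms, Lindenstrauss and Margulis \cite{lm} gave a logarithmic rate, and a polynomial rate was reached only recently by Lindenstrauss, Mohammadi, Wang and Yang \cite{lmwy}, as a consequence of an effective equidistribution theorem for unipotent flows. The exponent predicted by the volume computation is known for almost every ternary form \cite{gk}. The asymptotic count of values in an interval goes back to Eskin, Margulis and Mozes \cite{emm}, whose theorem excludes ternary forms; these were treated by Kim \cite{kim} under a Diophantine hypothesis.In positive characteristic the theory of unipotent flows is much less complete. Mohammadi \cite{mohammadi} proved the analogue of Margulis's theorem by a topological argument which gives no rate. We know of no effective result, even a logarithmic one, for general ternary forms. Our main theorem answers Problem~\ref{prob:main} over all large fields of characteristic at least $5$. Call $Q$ \emph{unimodular} if $A \in \GL_3(\F_q[[1/t]])$; such a form is automatically isotropic.

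\begin{thm} \label{th:main}
There is an absolute constant $q_0$ with the following property. Let $q \geq q_0$ be prime to $6$, and let $Q$ be a nondegenerate isotropic ternary form over $K_\infty$. Then there is a constant $c = c(Q)$ such that, for every $n \geq 1$, there is a nonzero $x \in \F_q[t]^3$ with
$$\deg x \leq n + c \quad \mbox{ and } \quad \deg Q(x) \leq - \frac{H_Q(n)}{100} + c.$$
If $Q$ is unimodular, one may take $c=6$.
\end{thm}

For instance, if the coefficients of an irrational form lie in an extension of $\F_q(t)$ of degree $d$, then Liouville's inequality gives $H_Q(n) \geq n/d - O(1)$. So the vectors of norm at most $X$ produce a value of size $O(X^{-1/(100d)})$, for every $X$.

Theorem~\ref{th:main} is deduced from a counting statement. Write $Q^*(w) = w \cdot A^{-1}w$ for the dual form, and let $N_Q(n,m)$ be the number of $x \in \F_q[t]^3$ with $\deg x \leq n$ and $\deg Q(x) < -m$.

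\begin{thm} \label{th:count}
There is an absolute constant $C$ with the following property. Let $q$ be prime to $6$, let $Q$ be unimodular, and let $n,m,\mu$ be integers with $\mu \geq 5$, $n \geq 60 \mu$ and $0 \leq m \leq \mu$. Suppose that
\begin{enumerate}
\item[(i)] $H_Q(n) > 50 \mu$;
\item[(ii)] neither $Q$ nor $Q^*$ takes a value of degree less than $-n$ at a nonzero vector in $\F_q[t]^3$ of degree at most $5\mu$.
\end{enumerate}
Then
$$\left| \frac{N_Q(n,m)}{q^{\,n-m+2}} - \left(1 + \frac{1}{q}\right) \right| \leq C^n q^{(m-\mu+1)/2}.$$
\end{thm}

When $\mu - m$ is a fixed positive multiple of $n$ and $q$ is large, this saves a power of $q^n$, even though the target is allowed to shrink like a power of $q^{-n}$. Corollary~\ref{cor:example} gives an example. The proof has a cohomological part and a geometric part, which we describe in turn.

\subsection{Sketch of proof: cohomology}

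The condition $\deg Q(x) < -m$ is a system of $2n+m+1$ quadratic equations in the $3n+3$ coefficients of $x$. There are too few variables for the Chevalley--Warning theorem to apply. We regard the variety $X$ of solutions as a linear section of a jet scheme $J$ of the cone $Q=0$, whose points are easy to count, and compare $X$ with a generic linear section of $J$.

The difference is measured by vanishing cycles, supported on the locus $\Sigma$ where the section fails to be transverse. This method goes back to Hooley and Katz \cite{hooley}. Sawin \cite{sawin} showed that, together with exponential bounds for Betti numbers and Deligne's theorem on weights, it gives power savings over a fixed large field.

In its usual form the method requires $\Sigma$ to have smaller dimension than $X$ is expected to have. That fails already for $x_1^2 - \epsilon x_2^2 - \alpha x_3^2$, with $\epsilon \in \F_q$ a nonsquare: the polynomial multiples of $(\sqrt{\epsilon},1,0)$ form a linear space in $\Sigma$ which is too large. However, this space is not defined over $\F_q$. We show in Proposition~\ref{pr:section} that nearly disjoint pieces of $\Sigma$ which Frobenius permutes without fixed points may be ignored, whatever their dimension.

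\subsection{Sketch of proof: geometry}

It remains to describe $\Sigma$. A point $x$ of $\Sigma$ comes with a polynomial covector $w$ which annihilates $x$ and is very nearly proportional to $Ax$. That is, $x$ lies on a rational line which is almost tangent to the conic $Q=0$. This is parallel to the lattice description of non-free rational curves used by Browning and Sawin \cite{bs}.

In characteristic zero, Lehmann, Riedl and Tanimoto \cite{lrt} use foliations to trace non-free sections of a Fano fibration to special subvarieties and covers. We need a statement in the same spirit, but in characteristic $p$, for a conic which need not be algebraic, and with control of heights. We prove it by differentiating $x$ and $w$ along a large family. If the line $w$ does not move, it has small height, and there are at most four such lines. If it does move, then the family has an osculating conic of small height which is very close to $Q$, contrary to hypothesis (i).

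\subsection{Further questions}

We do not reach the exponent predicted by the volume computation, and we have not tried to optimize the constant $1/100$. To approach the truth one would have to understand components of $\Sigma$ built from vectors of large height, to which the determinant arguments of section~\ref{sec:conics} do not apply.

We also treat only values near zero. In Theorem~\ref{th:main} the value $Q(x)$ may itself be zero. Theorem~\ref{th:count} does produce nonzero small values, but an effective statement on the density of $Q(\F_q[t]^3)$ in $K_\infty$ would need a further argument. Finally, the requirement that $q$ be large comes from the size of the Betti numbers, and we see no way to remove it within this method.

\section{Counting points on a special linear section} \label{sec:section}

This section contains all of the cohomology in the paper. Throughout, $k$ is an algebraic closure of $\F_q$, and cohomology has coefficients in $\Q_\ell$, for a prime $\ell \nmid q$, unless otherwise indicated.

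\subsection{Recollections}

Besides the Grothendieck--Lefschetz trace formula, we use the following facts.

\begin{itemize}
\item If $Y/\F_q$ is projective, the eigenvalues of geometric Frobenius on $H^i(Y_k)$ have absolute value at most $q^{i/2}$ \cite{weil2}.
\item There is an absolute constant $C_0$ such that a subscheme of $\mathbb{A}^N_{\F_q}$ defined by $M$ equations of degree at most $2$ has total compactly supported Betti number at most $C_0^{N+M}$ \cite[Theorem 12]{katz}. Decomposing $\PP^N$ into affine spaces, we get a bound of the same shape for projective schemes.
\item Vanishing cycles commute with smooth pullback, and they are zero for a constant family \cite[Corollaire 2.16]{finitude}.
\item If the generic fiber of a family over a trait has dimension at most $r$, the nearby cycle sheaf $R^j\Psi\, \Q_\ell$ has support of dimension at most $r-j$ \cite[4.4.2]{bbd}.
\end{itemize}

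We also need a well-known form of the weak Lefschetz theorem which allows singularities.

\begin{lem} \label{lem:lefschetz}
Let $J \subset \PP^N_{\F_q}$ be closed, of dimension $r+c$. Let $J_\eta$ be its intersection with the generic linear subspace of codimension $c$, a scheme over the function field of the Grassmannian. For $i>r$ there is a Galois-equivariant isomorphism $H^i(J_{\bar\eta}) \cong H^{i+2c}(J_k)(c)$.
\end{lem}

\begin{proof}
After a regular extension of the base field, the generic subspace is an intersection of $c$ independent generic hyperplanes. So it suffices to treat the generic hyperplane section $Y_1$ of a projective scheme $Y$. The universal hyperplane section is a divisor in $Y \times \check{\PP}^N$ which is smooth over $Y$. Relative purity, localized at the generic point of $\check{\PP}^N$, therefore identifies $H^{i+2}_{Y_1}(Y)$ with $H^i(Y_1)(-1)$. Since $Y \setminus Y_1$ is affine, Artin's vanishing theorem shows that $H^{i+2}_{Y_1}(Y) \to H^{i+2}(Y)$ is an isomorphism for $i > \dim Y - 1$.
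\end{proof}

\subsection{Non-transverse loci permuted by Frobenius}

Let $V$ be an $\F_q$-vector space of dimension $N$, and let $J \subset \PP(V)$ be defined by at most $N$ quadrics. Suppose that a smooth algebraic group $G/\F_q$, with Lie algebra $\g$, acts linearly on $V$ and preserves $J$. Let $L \subset V$ be a subspace of codimension $c$, and put
$$X = J \cap \PP(L), \qquad r = \dim J - c.$$

\begin{defn}
A point $[v] \in X(k)$ is \emph{transverse} if $L_k + \g_k v = V_k$. We write $\Sigma \subset X_k$ for the closed set of points which are not transverse.
\end{defn}

\begin{prop} \label{pr:section}
Let $0 \leq s \leq r$. Suppose that $\Sigma$ is a union of closed subsets $Z_0, Z_1, \dots, Z_l$, with $l \geq 0$, such that
\begin{enumerate}
\item $Z_0$ is stable under Frobenius and has dimension at most $s$;
\item $Z_a \cap Z_b \subset Z_0$ whenever $a \neq b$;
\item Frobenius permutes $Z_1, \dots, Z_l$ without fixing any index.
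\end{enumerate}
Then, for an absolute constant $C_1$,
$$\left| \#X(\F_q) - q^{-c}\, \#J(\F_q) \right| \leq C_1^N q^{(r+s+2)/2}.$$
\end{prop}

\begin{proof}
Let $S = \Spec \F_q[[z]]$, with generic point $\eta$. Using algebraically independent power series as coordinates, choose a map from $S$ to the Grassmannian which sends the closed point to $L$ and $\eta$ to the generic point. This gives a family of linear spaces $\LL \subset \PP(V)_S$, and a proper family $\XX = J_S \cap \LL$ with special fiber $X$. The latter need not be flat. Let $\Phi$ be the cone of $\Q_\ell \to R\Psi\,\Q_\ell$ on $X_k$. There is an exact sequence
\begin{equation} \label{eq:les}
\cdots \to H^i(X_k) \to H^i(\XX_{\bar\eta}) \to H^i(X_k,\Phi) \to H^{i+1}(X_k) \to \cdots,
\end{equation}
equivariant for an element $\sigma \in \Gal(\bar\eta/\eta)$ lifting geometric Frobenius.

We first check that $\Phi$ is supported on $\Sigma$. If $x$ is transverse, the action map $G \times \LL \to \PP(V)_S$ is smooth at $(1,x)$. The preimage of the constant family $J_S$ is $G \times \XX$, so $G \times \XX$ has no vanishing cycles at $(1,x)$. As $G$ is smooth, $\XX$ has none at $x$.

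The group $H^a(Z_0, R^j\Psi\,\Q_\ell)$ is zero unless $a \leq 2\min(s,r-j) \leq s+r-j$, and $H^a(Z_0)$ is zero for $a > 2s$. Hence $H^i(Z_0,\Phi) = 0$ for $i>r+s$. Put $i_0 = r+s+2$. For $i \geq i_0$ we obtain
$$H^i(X_k,\Phi) \cong H^i_c(\Sigma \setminus Z_0,\Phi) = \bigoplus_{a=1}^l H^i_c(Z_a \setminus Z_0,\Phi).$$
The element $\sigma$ carries each summand to a different one. Its trace is therefore zero, separately in each degree $i \geq i_0$.

Now truncate \eqref{eq:les} to
$$0 \to I \to H^{i_0}(X_k,\Phi) \to H^{i_0+1}(X_k) \to H^{i_0+1}(\XX_{\bar\eta}) \to \cdots,$$
where $I$ is a quotient of $H^{i_0}(\XX_{\bar\eta})$. By Lemma~\ref{lem:lefschetz}, the alternating sums over $i>i_0$ of the traces on $H^i(X_k)$ and on $H^{i+2c}(J_k)(c)$ differ, up to sign, by the trace on $I$, which is a quotient of $H^{i_0+2c}(J_k)(c)$. The alternating sums over all $i$ are $\#X(\F_q)$ and $q^{-c}\,\#J(\F_q)$. So the difference of these two numbers is a signed sum of eigenvalues of absolute value at most $q^{i_0/2}$. The number of terms is at most the total Betti number of $X$ plus twice that of $J$, and Katz's bound completes the proof.
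\end{proof}

\begin{rem}
We did not need to bound the dimensions of the groups $H^i_c(Z_a \setminus Z_0,\Phi)$, or the eigenvalues of $\sigma$ on their sum.
\end{rem}

\section{Points and lines close to a conic} \label{sec:conics}

In this section and the next, $q$ is prime to $6$ and $Q$ is unimodular. Here we show that if $Q$ is not close to a rational form, then few points and lines of small height can be very close to the conic $Q=0$.

\subsection{Conventions}

Put $\pi = 1/t$. For any field $E \supset \F_q$ we work over $E((\pi))$, with valuation ring $\OO = E[[\pi]]$. We write $P_n$ for the polynomials in $t$ of degree at most $n$. A polynomial vector is \emph{primitive} if its entries are coprime. Degrees in a subspace $N \subset E((\pi))^3$, and in its tensor constructions, are measured using a basis of $N \cap \OO^3$.

If $\deg a = 0$ and $n \geq 1$ is an integer, then $\prox(a,b) \geq n$ if and only if $b$ is proportional to a vector congruent to $a$ modulo $\pi^n$. It follows that $\prox(a,c) \geq \min(\prox(a,b),\prox(b,c))$. From the definition,
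\begin{equation} \label{eq:gap}
\prox(a,b) \leq \deg a + \deg b \quad \mbox{if $a,b$ are non-proportional polynomial vectors.}
\end{equation}

The function $H_Q$ does not change if we allow $A_0$ to have entries in $E[t]$. Indeed, expand such an $A_0$ in an $\F_q$-basis of $E$. Some component $A_1$ has $\deg A_1 = \deg A_0$, and every component has $\deg (A \wedge A_1) \leq \deg (A \wedge A_0)$.

\begin{defn}
The \emph{precision} of a nonzero vector $x$ is $\pr(x) = 2\deg x - \deg Q(x)$. The precision of a nonzero covector $w$ is $\pr^*(w) = 2 \deg w - \deg Q^*(w)$. Both take values in $[0,\infty]$.
\end{defn}

\begin{lem} \label{lem:plane}
Let $N = w^\perp$. There are coordinates $\ell_1,\ell_2$ on $N \cap \OO^3$ in which $Q|_N = u_1\ell_1^2 + u_2 \ell_2^2$, with $\deg u_1 = 0$ and $\deg u_2 = -\pr^*(w)$.
\end{lem}

\begin{proof}
A nondegenerate ternary form has no totally isotropic plane, so $Q|_N$ is nonzero modulo $\pi$. It can therefore be diagonalized over $\OO$ with $u_1$ a unit. The Gram determinant of a basis $y_1,y_2$ of $N \cap \OO^3$ is $\det A \cdot Q^*(y_1 \times y_2)$, and $y_1 \times y_2$ is a multiple of $w$ of degree zero.
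\end{proof}

\subsection{A determinant lemma}

We identify a symmetric matrix $A$ with the linear form $ab \mapsto a \cdot Ab$ on the symmetric square, so that $A(x^2) = Q(x)$.

\begin{lem} \label{lem:det}
Let $U$ be a vector space over $E((\pi))$ with a chosen basis, and let $\phi$ be a linear form on $U$ of degree $0$. Let $Y_1, \dots, Y_s \in U$ be independent, with $\deg Y_i \leq a_i$ and $\deg \phi(Y_i) \leq a_i - T$. Put $\Omega = Y_1 \wedge \dots \wedge Y_s$ and $\Delta = \sum a_i - \deg \Omega$.
\begin{enumerate}
\item If $\dim U = s$, then $T \leq \Delta$.
\item If $\dim U = s+1$, and $\Omega$ is regarded as the linear form $Y \mapsto \det(Y_1, \dots, Y_s, Y)$, then $\prox(\phi,\Omega) \geq T - \Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The contraction of $\Omega$ with $\phi$ is $\sum_i \pm \phi(Y_i) \bigwedge_{j \neq i} Y_j$, which has degree at most $\sum a_i - T$. Its degree equals $\deg \Omega$ in the first case and $\deg(\phi \wedge \Omega)$ in the second.
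\end{proof}

\subsection{Exceptional vectors}

From now until the end of section~\ref{sec:families}, we fix $n,m,\mu$ as in Theorem~\ref{th:count}, and we assume hypothesis (i), that $H_Q(n) > 50\mu$.

\begin{defn}
A primitive $x \in k[t]^3$ is an \emph{exceptional vector} if $\deg x \leq 5\mu$ and $\pr(x) \geq n + 50\mu$. A primitive $w \in k[t]^3$ is an \emph{exceptional covector} if $\deg w \leq \mu$ and $\pr^*(w) \geq n + 10\mu$. We consider both up to scalars.
\end{defn}

\begin{prop} \label{pr:exceptional}
There are at most four exceptional vectors and at most four exceptional covectors. An exceptional vector is annihilated by at most one exceptional covector.
\end{prop}

\begin{proof}
Put $b = 5\mu$. Suppose that three exceptional vectors $x_1,x_2,x_3$ lie in a plane $N$. Their squares form a basis of $\Sym^2 N$, and the wedge of the squares has degree $\sum_{i<j} \deg (x_i \times x_j) \geq 0$. By Lemma~\ref{lem:plane}, $Q|_N$ has degree $0$. So the first part of Lemma~\ref{lem:det} gives $n + 10b \leq 6b$, which is false.

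Five points of a projective plane, no three collinear, impose independent conditions on conics. If there were five exceptional vectors, the wedge $\Omega$ of their squares would thus be a nonzero symmetric polynomial matrix of degree at most $10b$. The second part of Lemma~\ref{lem:det} would give $\prox(A,\Omega) \geq n$, contradicting (i).

The same argument applies to $Q^*$ with $b = \mu$. Five exceptional covectors would give an $\Omega$ of degree at most $10\mu$ with $\prox(A^{-1},\Omega) \geq n$. Since $A$ is invertible over $\OO$, the adjugate of $\Omega$ is then proportional to a matrix congruent to $A$ modulo $\pi^n$. It has degree at most $20\mu$, again contradicting (i).

Finally, let $x$ and $w$ be exceptional with $w \cdot x = 0$. Rescale $x$ to have degree $0$, and use the coordinates of Lemma~\ref{lem:plane}. Both $Q(x)$ and $u_2$ have degree at most $-n$, so $\deg \ell_1(x) \leq -n/2$. The covector $Ax$ thus has degree at most $-n/2$ on $w^\perp$, which means that $\prox(Ax,w) \geq n/2$. If $w'$ is a second exceptional covector annihilating $x$, then $\prox(w,w') \geq n/2 > 2\mu$, and $w'$ is proportional to $w$ by \eqref{eq:gap}.
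\end{proof}

\section{Families of obstructed vectors} \label{sec:families}

Our aim here is to show that the variety of solutions satisfies the hypotheses of Proposition~\ref{pr:section}.

\subsection{The variety of solutions} \label{ss:variety}

Put $M = 2n+m+1$ and $R = \F_q[\pi]/\pi^M$. Let $V = R^3$, and let $J \subset \PP(V)$ be defined by the $M$ quadrics which say that $Q(v) = 0$ in $R$. Let $L = \pi^n P_n^3$, the space of vectors which are polynomials in $\pi$ of degree at most $n$. Via $x \mapsto \pi^n x$, the section $X = J \cap \PP(L)$ is the projective scheme of vectors $x \in P_n^3$ with $\deg Q(x) < -m$.

For $G$ we take the Weil restriction from $R$ to $\F_q$ of $\SO(Q) \times \mathbb{G}_m$. It is smooth and preserves $J$. Its Lie algebra contains the scalars in $R$, and the operators
\begin{equation} \label{eq:so}
v \mapsto (a \cdot Av)\, b - (b \cdot Av)\, a \qquad (a,b \in R^3).
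\end{equation}

\begin{defn}
A primitive vector $x \in E[t]^3$ of degree $\beta$ is \emph{obstructed} if the map
$$P_\beta^3 \to t^{2\beta}\OO \, / \, (Q(x)\OO + t^{2\beta-M}\OO), \qquad y \mapsto y \cdot Ax,$$
is not surjective.
\end{defn}

\begin{lem} \label{lem:transverse}
If $[x] \in \Sigma$, then the primitive part of $x$ is obstructed.
\end{lem}

\begin{proof}
Let $x_0$ be the primitive part, of degree $\beta$, and suppose that it is not obstructed. Write $v = \pi^n x = \pi^e \hat v$ with $\deg \hat v = 0$. Then $e + \beta \leq n$, and $\hat v$ is a unit multiple of $\pi^\beta x_0$. Since $L$ surjects onto $V/\pi^e V$, it is enough to show that $\pi^e y \in L + \g v$ for every $y \in \OO^3$.

By assumption, there is a $y_1 \in \pi^\beta P_\beta^3$ such that $(y-y_1) \cdot A\hat v$ lies in the ideal $(Q(\hat v), \pi^M)$. Choose $a \in \OO^3$ with $a \cdot A\hat v = 1$. We can then write
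$$y - y_1 = f \hat v + f' \pi^M a + b$$
with $f,f' \in \OO$ and $b \cdot A\hat v = 0$. Now $\pi^e y_1 \in L$, the vector $fv$ lies in $\g v$, and the operator \eqref{eq:so} sends $v$ to $\pi^e b$.
\end{proof}

\begin{lem} \label{lem:obstructed}
If $x$ is obstructed, of degree $\beta$, then there are $\lambda \in E((\pi))$ and a primitive $w \in E[t]^3$ such that
\begin{equation} \label{eq:obstructed}
\lambda A x = w + \eta, \qquad \deg \eta \leq -\beta-2, \qquad \deg (\lambda Q(x)) \leq -2.
\end{equation}
\end{lem}

\begin{proof}
A nonzero functional on the cokernel sends $\xi \in t^{2\beta}\OO$ to the coefficient of $t^{-1}$ in $\lambda \xi$, for some $\lambda$ of degree at least $-2\beta-1$. It kills $Q(x)\OO$, so $\deg(\lambda Q(x)) \leq -2$. It kills the image of $P_\beta^3$, so the coefficients of $t^{-1}, \dots, t^{-\beta-1}$ in $\lambda Ax$ vanish. As $\deg (\lambda Ax) \geq -\beta-1$, the polynomial part $w$ of $\lambda Ax$ is nonzero. Dividing $\lambda$, $w$ and $\eta$ by the content of $w$ preserves \eqref{eq:obstructed}.
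\end{proof}

\subsection{Differentiating along a family}

Let $W \subset \PP(P_\beta^3)_k$ be an irreducible, locally closed subvariety of dimension $D \geq 1$ whose generic point is primitive of degree $\beta$ and obstructed. Put
$$E = k(W), \qquad d = D-1, \qquad \nu = \beta - d.$$
Let $x \in E[t]^3$ be the generic point, scaled so that one of its coefficients is $1$. Take $\lambda, w, \eta$ as in Lemma~\ref{lem:obstructed}, and put $h = \deg w$, so that $\deg \lambda = h - \beta$.

The $E$-vector space $\Der_k(E)$ has dimension $D$. Its elements act on $E((\pi))$ coefficient by coefficient. They kill $A$ and do not raise degrees. For $\partial \in \Der_k(E)$, the polynomials
$$w \cdot x = \lambda Q(x) - \eta \cdot x \quad \mbox{ and } \quad w \cdot \partial x = \tfrac12 \lambda\, \partial (Q(x)) - \eta \cdot \partial x$$
have negative degree, so they vanish. It follows that $\partial w \cdot x = 0$ as well. Since $x$ and $w$ are primitive, there are polynomials $f_\partial, g_\partial \in E[t]$ with
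\begin{equation} \label{eq:fg}
x \times \partial x = f_\partial\, w, \quad w \times \partial w = g_\partial\, x, \qquad \deg f_\partial \leq 2\beta - h, \quad \deg g_\partial \leq 2h - \beta.
\end{equation}
The map $\partial \mapsto f_\partial$ is $E$-linear and injective. Indeed, if $f_\partial = 0$ then $\partial x$ is a scalar multiple of $x$, hence zero by our scaling, and the coefficients of $x$ generate $E$.

Expanding $(x \times \partial x) \times \partial w$ in two ways gives $\partial w \cdot \partial x = -f_\partial g_\partial$. Differentiating $w \cdot \partial x = 0$, we get
\begin{equation} \label{eq:wronskian}
w \cdot \partial^2 x = f_\partial g_\partial, \qquad \det(x,\partial x,\partial^2 x) = f_\partial^2 g_\partial.
\end{equation}

The ratio $g_\partial/f_\partial$ plays the role of the curvature of the family. The next lemma says that it does not depend on $\partial$, and that it is close to the curvature of the conic.

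\begin{lem} \label{lem:curvature}
Put $\kappa = \lambda^3 \det A$. Then $\deg(g_\partial - \kappa f_\partial) \leq h - 2\beta - 2$ for all $\partial$. Moreover, there is a $\kappa_0 \in E(t)$ with $g_\partial = \kappa_0 f_\partial$ for all $\partial$.
\end{lem}

\begin{proof}
Substitute $w = \lambda Ax - \eta$ and $\partial w = \lambda A \partial x + (\partial \lambda) Ax - \partial \eta$. Modulo vectors of degree at most $h-\beta-2$, we find
$$w \times \partial w \equiv \lambda^2 (Ax \times A \partial x) = \lambda^2 (\det A) f_\partial\, A^{-1} w \equiv \kappa f_\partial\, x.$$
The last step uses the bound on $\deg f_\partial$ in \eqref{eq:fg}. This proves the first claim. For two derivations, the polynomial
$$f_{\partial_1} g_{\partial_2} - f_{\partial_2} g_{\partial_1} = f_{\partial_1}(g_{\partial_2} - \kappa f_{\partial_2}) - f_{\partial_2}(g_{\partial_1} - \kappa f_{\partial_1})$$
then has degree at most $-2$, so it is zero.
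\end{proof}

We first treat the families with no curvature.

\begin{prop} \label{pr:line}
If $\kappa_0 = 0$, then
$$2h \leq \nu - 2, \qquad \pr(x) \leq 3\beta + 3\nu, \qquad \pr^*(w) \geq \min(2\beta+4, \pr(x)).$$
\end{prop}

\begin{proof}
The $f_\partial$ form a space of dimension $d+1$, so we may choose $\partial$ with $\deg f_\partial \geq d$. Lemma~\ref{lem:curvature} gives $3(h-\beta) + d \leq h - 2\beta - 2$, which is the first inequality.

By \eqref{eq:wronskian}, $\partial^2 x$ lies in the plane $N = w^\perp$, which is spanned by $x$ and $\partial x$. The vectors $Y_i = \partial^i(x^2)$, for $i = 0,1,2$, therefore lie in $\Sym^2 N$. Their wedge is $4\, x^2 \wedge x\,\partial x \wedge (\partial x)^2$, of degree $3 \deg(x \times \partial x) \geq 3d$. Each $Y_i$ has degree at most $2\beta$, and $A(Y_i) = \partial^i(Q(x))$ has degree at most $2\beta - \pr(x)$. Lemma~\ref{lem:det} gives $\pr(x) \leq 6\beta - 3d$, which is the second inequality.

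For the third, recall that $\eta \cdot x = \lambda Q(x)$. Hence $Q^*(w) = Q^*(\lambda Ax - \eta) = Q^*(\eta) - \lambda^2 Q(x)$, which has degree at most $\max(-2\beta-4,\ 2h - \pr(x))$.
\end{proof}

\subsection{The osculating conic}

\begin{prop} \label{pr:conic}
If $\kappa_0 \neq 0$, then $\nu \geq 0$. If in addition $\beta > 4\nu$, there is a nonzero symmetric $A_1 \in M_3(E[t])$ with
$$\deg A_1 \leq 10(4\nu+1) \quad \mbox{ and } \quad \prox(A,A_1) \geq \pr(x) - 10(4\nu+1).$$
\end{prop}

\begin{proof}
Write $\kappa_0 = u/v$ in lowest terms, with $v$ monic. The polynomials $f_\partial/v = g_\partial/u$ form a space of dimension $d+1$, so one of them has degree at least $d$. From \eqref{eq:fg} and Lemma~\ref{lem:curvature} we get
\begin{equation} \label{eq:uv}
\deg v + d \leq 2\beta - h, \qquad \deg u + d \leq 2h - \beta,
\end{equation}
\begin{equation} \label{eq:kappa}
\deg(\kappa - \kappa_0) \leq h - 2\beta - 2 - \deg v - d.
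\end{equation}
Adding twice the first inequality in \eqref{eq:uv} to the second gives $3d \leq 3\beta$, so $\nu \geq 0$. Now assume $\beta > 4\nu$. We proceed in three steps.

\medskip
\emph{Step 1: $\lambda$ is nearly constant in many directions.} Let
$$\DD = \{\partial \in \Der_k(E) \; : \; \deg \partial\lambda \leq -2\beta-2\}.$$
The requirement $\partial u = \partial v = 0$ imposes at most $\deg u + \deg v + 1$ linear conditions on $\partial$. When it holds, $\partial(\kappa - \kappa_0) = 3 \lambda^2 (\det A)\, \partial \lambda$. Since $3$ is invertible, \eqref{eq:kappa} gives
$$\deg \partial\lambda \leq -2\beta - 2 + e, \quad \mbox{ where } e = 2\beta - h - \deg v - d \geq 0.$$
So $e$ further linear conditions put $\partial$ in $\DD$. By \eqref{eq:uv}, the total number of conditions is at most
$$\deg u + 2\beta - h - d + 1 \leq \beta + h - 2d + 1 \leq 3\nu + 1.$$
As $D = \beta - \nu + 1$, we conclude that $\dim \DD \geq \beta - 4\nu > 0$.

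\medskip
\emph{Step 2: the family lies on a conic.} Let $\BB$ be the set of pairs $(y,z)$ of vectors in $E[t]^3$ with
$$\deg y \leq \beta \quad \mbox{ and } \quad \deg(\lambda Ay - z) \leq -\beta-2.$$
It contains $(x,w)$, and it is stable under $\DD$. If $(y,z)$ and $(y',z')$ lie in $\BB$, then the symmetry of $A$ shows that the polynomial $y \cdot z' - y' \cdot z$ has negative degree. Thus
\begin{equation} \label{eq:isotropic}
y \cdot z' = y' \cdot z.
\end{equation}
Take a nonzero $\partial \in \DD$. By \eqref{eq:wronskian}, the vectors $x, \partial x, \partial^2 x$ form a basis of $E(t)^3$. Define $A_0 \in M_3(E(t))$ by $A_0 \partial^i x = \partial^i w$ for $i = 0,1,2$. By \eqref{eq:isotropic}, $A_0$ is symmetric, and $z = A_0 y$ for every $(y,z) \in \BB$. In particular $A_0$ does not depend on $\partial$. Since $\BB$ is stable under $\DD$, differentiating $z = A_0y$ shows that every element of $\DD$ kills $A_0$. Finally, $A_0(x^2) = w \cdot x = 0$.

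\medskip
\emph{Step 3: the conic has small height and is close to $Q$.} For a nonzero $\partial \in \DD$, write primes for derivatives, and put $Y_i = \partial^i(x^2)$. Thus
\begin{gather*}
Y_0 = x^2, \qquad Y_1 = 2xx', \qquad Y_2 = 2(x')^2 + 2xx'', \\
Y_3 = 6x'x'' + 2xx''', \qquad Y_4 = 6(x'')^2 + 8x'x''' + 2xx''''.
\end{gather*}
Let $\Omega_\partial = Y_0 \wedge \dots \wedge Y_4$, regarded as a symmetric matrix. It has polynomial entries, of degree at most $10\beta$. We evaluate it on $xx''$ by working in the basis of monomials in $x,x',x''$. The symmetric square of a $3 \times 3$ matrix has determinant equal to the fourth power of the original determinant, so
$$\Omega_\partial(xx'') = \pm 144 \det(x,x',x'')^4 = \pm 144\, f_\partial^8 g_\partial^4 \neq 0.$$
In particular the $Y_i$ are independent. They are all killed by $A_0$, because $A_0(Y_i) = \partial^i(A_0(x^2)) = 0$. So $\Omega_\partial$ is proportional to $A_0$. Since $A_0(xx'') = w \cdot x'' = f_\partial g_\partial$, we have
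$$\Omega_\partial = \pm 144\, \kappa_0^3 f_\partial^{10} A_0.$$

Let $f$ be the greatest common divisor of the $f_\partial$ with $\partial \in \DD$. The last formula shows that $A_1 = \kappa_0^3 f^{10} A_0$ has polynomial entries. By Step 1, we may choose $\partial \in \DD$ with $\deg(f_\partial/f) \geq \beta - 4\nu - 1$. For this choice,
$$\deg A_1 + 10(\beta - 4\nu - 1) \leq \deg \Omega_\partial \leq 10\beta.$$
This gives the bound on $\deg A_1$. Since $\deg A_1 \geq 0$, it also gives $10\beta - \deg \Omega_\partial \leq 10(4\nu+1)$. As before, $A(Y_i)$ has degree at most $2\beta - \pr(x)$, so the second part of Lemma~\ref{lem:det} yields the bound on $\prox(A,A_1) = \prox(A,\Omega_\partial)$.
\end{proof}

\subsection{The non-transverse locus}

\begin{thm} \label{th:sigma}
Outside a subset of dimension at most $n-\mu$, every point of $\Sigma$ is either a polynomial multiple of an exceptional vector or is annihilated by an exceptional covector.
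\end{thm}

\begin{proof}
For $\beta + j \leq n$, let $W_{\beta,j} \subset \PP(P_\beta^3)_k$ be the set of obstructed vectors $x$ of degree $\beta$ with $\deg Q(x) < -m-2j$. By Lemma~\ref{lem:transverse}, every point of $\Sigma$ is the product of a point of some $W_{\beta,j}$ and a polynomial of degree $j$.

Where $\min(\pr(x),M)$ is constant, being obstructed is a closed condition on the rank of a matrix. So $W_{\beta,j}$ is a finite union of irreducible, locally closed subvarieties $W$ with obstructed generic point. If $D = \dim W$, then $W$ contributes a subset of dimension at most $D+j$. We may therefore assume that $D + j \geq n - \mu$, and in particular that $D \geq \beta - \mu$.

We always have $D \leq \beta+1$. This is trivial if $D=0$, and otherwise it is the inequality $\nu \geq 0$, which follows from Proposition~\ref{pr:line} or~\ref{pr:conic}. Hence $\beta + j \geq n-\mu-1$, and every point $x$ of $W$, including the generic point, satisfies
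\begin{equation} \label{eq:precision}
\pr(x) \geq 2\beta + 2j + m + 1 \geq 2n - 2\mu - 1 \geq n + 50\mu.
\end{equation}
If $\beta \leq 5\mu$, then $W$ consists of exceptional vectors and we are done.

Suppose then that $\beta > 5\mu$. We have $D \geq 1$ and $\nu \leq \mu+1$, so $4\nu+1 \leq 5\mu < \beta$. If $\kappa_0$ were nonzero, Proposition~\ref{pr:conic} and \eqref{eq:precision} would give $H_Q(n) \leq 50\mu$, contrary to (i). So Proposition~\ref{pr:line} applies. It gives $\deg w \leq \mu$, and also $3\beta + 3\mu + 3 \geq 2n - 2\mu - 1$. Since $n \geq 60\mu$, the latter implies
$$2\beta + 4 \geq \frac{4n - 10\mu}{3} \geq n + 10\mu.$$
Therefore $\pr^*(w) \geq n + 10\mu$. Thus $[w]$ is an $E$-valued point of the constructible set of exceptional covectors. That set is finite by Proposition~\ref{pr:exceptional}, so $[w]$ is defined over $k$. It annihilates the generic point of $W$, and hence all of $W$.
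\end{proof}

\begin{cor} \label{cor:sigma}
If hypothesis (ii) of Theorem~\ref{th:count} also holds, then $\Sigma$ satisfies the conditions of Proposition~\ref{pr:section} with $s = n-\mu$.
\end{cor}

\begin{proof}
We form a list $Z_1, \dots, Z_l$ of closed subsets of $\Sigma$ as follows. For each exceptional covector, take the points of $\Sigma$ which it annihilates. For each exceptional vector which is annihilated by no exceptional covector, take its polynomial multiples in $\Sigma$. Frobenius permutes the list. By (ii), no exceptional vector or covector is defined over $\F_q$, so no index is fixed.

Two members of the list can meet only if they come from two covectors $w$ and $w'$. The intersection then consists of multiples of the primitive part $x$ of $w \times w'$, and $\deg x \leq 2\mu$. If its dimension exceeded $n-\mu$, then $X$ would contain the product of $x$ with a polynomial of degree greater than $n-\mu$. This would give $\pr(x) > 2n - 2\mu$. So $x$ would be an exceptional vector annihilated by both $w$ and $w'$, contradicting Proposition~\ref{pr:exceptional}.

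Let $Z_0$ be the union of the pairwise intersections with the closure of $\Sigma \setminus (Z_1 \cup \dots \cup Z_l)$. It is stable under Frobenius, and has dimension at most $n-\mu$ by Theorem~\ref{th:sigma}.
\end{proof}

\section{Oppenheim's conjecture over function fields}

\subsection{Counting small values}

\begin{proof}[Proof of Theorem~\ref{th:count}]
We keep the notation of section~\ref{ss:variety}, and begin by counting the vectors $v \in R^3$ with $Q(v) = 0$. Suppose that $v$ is divisible by exactly $\pi^e$, with $2e < M$. The condition is that $v/\pi^e$ be isotropic modulo $\pi^{M-2e}$. There are $q^2-1$ nonzero isotropic vectors modulo $\pi$, so by Hensel's lemma the number of such $v$ is
$$(q^2-1)\, q^{2(M-2e-1)} q^{3e} = (1-q^{-2})\, q^{2M-e}.$$
The remaining $q^{3\lfloor M/2 \rfloor}$ vectors are all solutions. The total is
$$(1+q^{-1})\, q^{2M} + O(q^{3M/2}),$$
with an absolute implied constant. The same holds over every finite extension of $\F_q$, so $\dim J = 2M-1$.

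The codimension of $L$ is $c = 3M - 3n - 3$. Thus $2M - c = n-m+2$ and $r = n-m+1$, while $3M/2 - c \leq 3/2$. By Corollary~\ref{cor:sigma}, Proposition~\ref{pr:section} applies with $s = n-\mu$ and $N = 3M \leq 9n$. Since $N_Q(n,m) = 1 + (q-1)\, \#X(\F_q)$, we obtain
$$N_Q(n,m) = (1+q^{-1})\, q^{\,n-m+2} + O\left(C_1^{9n}\, q^{\,n - (m+\mu)/2 + 5/2}\right).$$
Dividing by $q^{\,n-m+2}$ gives the theorem.
\end{proof}

\subsection{Finding a small value}

To deduce Theorem~\ref{th:main} we must remove hypotheses (i) and (ii). If the second fails, a small value can be found directly.

\begin{lem} \label{lem:direct}
Let $Q$ be unimodular and let $n,m,\mu$ be as in Theorem~\ref{th:count}. If hypothesis (ii) fails, there is a nonzero $x \in \F_q[t]^3$ with $\deg x \leq n$ and $\deg Q(x) < -m$.
\end{lem}

\begin{proof}
This is clear if (ii) fails for $Q$. Otherwise there is a nonzero $w \in \F_q[t]^3$, of degree $h \leq 5\mu$, with $\pr^*(w) > n$. Take coordinates on $w^\perp$ as in Lemma~\ref{lem:plane}, and put $\beta = h+m$. The vectors $x \in P_\beta^3$ with $w \cdot x = 0$ form a space of dimension at least $2\beta + 2 - h = \beta + m + 2$. The requirement $\deg \ell_1(x) \leq -m-1$ imposes $\beta + m + 1$ linear conditions, so it is met by some $x \neq 0$. Then $\deg Q(x) \leq \max(-2m-2,\ 2\beta - n) < -m$.
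\end{proof}

Hypothesis (i) is arranged by a choice of scale. This is also what makes $q_0$ independent of $Q$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose first that $Q$ is unimodular, and put $H = H_Q(n)$. The polynomial part of $t^n A$ shows that $H \leq n$. If $H < 600$, any nonzero constant vector $x$ will do. Otherwise put
$$\mu = \lfloor H/60 \rfloor, \qquad m = \lfloor H/100 \rfloor, \qquad n_1 = \min(n,2H),$$
so that $n_1 \geq 60\mu$.

We claim that $H_Q(n_1) > 50\mu$. This is clear if $n_1 = n$. If $n_1 = 2H < n$, let $A_0$ be a matrix of degree $H$ with $\prox(A,A_0) \geq n$, and suppose that $A_1$ has degree at most $50\mu < H$ and $\prox(A,A_1) \geq 2H$. Then $\prox(A_0,A_1) \geq 2H$, so $A_0$ and $A_1$ are proportional by \eqref{eq:gap}. But then $\prox(A,A_1) \geq n$, contradicting the minimality of $H$.

If hypothesis (ii) fails for $(n_1,m,\mu)$, we apply Lemma~\ref{lem:direct}. If it holds, we apply Theorem~\ref{th:count}, in which we may assume $C \geq 1$. We have $(m-\mu+1)/2 \leq 1 - H/300 \leq -H/600$, so the error term is at most $C^{2H} q^{-H/600}$. This is less than $1/2$ as soon as $q \geq q_0 = (2C)^{1200}$, and then $N_Q(n_1,m) > 1$. In both cases we find a nonzero $x$ with $\deg x \leq n$ and $\deg Q(x) \leq -m-1 \leq -H/100$.

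Now let $Q$ be any nondegenerate isotropic form. It is similar over $K_\infty$ to the unimodular form $x_1x_3 - x_2^2$. Unimodularity is an open condition, and $\GL_3(\F_q(t))$ is dense in $\GL_3(K_\infty)$. Clearing denominators, we find a nonsingular $\gamma \in M_3(\F_q[t])$ such that $Q \circ \gamma$ is a scalar multiple of a unimodular form $Q'$. Composition with the adjugate of $\gamma$ carries polynomial approximations of $Q'$ to polynomial approximations of $Q$, changing degrees and proximities by bounded amounts. So $H_{Q'}(n+c') \geq H_Q(n) - c'$ for some constant $c'$. Apply the unimodular case to $Q'$ at scale $n+c'$, and multiply the resulting vector by $\gamma$.
\end{proof}

\begin{rem}
The linear dependence on the height of the approximating form is of the right order. Suppose that $Q$ is unimodular, and that $A_0$ is a polynomial matrix of degree $H$ whose form is anisotropic over $\F_q(t)$, with $\prox(A,A_0) > H + 2n$. Then $\deg Q(x) \geq -H$ for every nonzero $x$ of degree at most $n$.
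\end{rem}

We end by returning to the example from the introduction. It has the conjugate exceptional vectors $(\pm\sqrt{\epsilon},1,0)$, and these make no contribution to the count.

\begin{cor} \label{cor:example}
Let $\tau \geq 2$, and let $q$ be prime to $6$ and sufficiently large in terms of $\tau$. Let $\epsilon \in \F_q$ be a nonsquare, and let $\alpha \in K_\infty$ have degree $0$ and satisfy $\deg(\alpha - a/b) \geq -\tau \deg b - O(1)$ for all polynomials $a$ and $b \neq 0$. Then for $Q = x_1^2 - \epsilon x_2^2 - \alpha x_3^2$ we have
$$N_Q(n,m) = \left(1 + \frac{1}{q} + O\big(q^{-n/(400\tau)}\big)\right) q^{\,n-m+2}$$
as $n \to \infty$, uniformly for $0 \leq m \leq n/(100\tau)$. In particular, for large $n$, every integer between $-n/(100\tau)$ and $-1$ is the degree of $Q(x)$ for some $x$ of degree at most $n$.
\end{cor}

\begin{proof}
Take $\mu = \lfloor n/(60\tau) \rfloor$. If (i) failed, the ratio of two diagonal entries of the approximating matrix would give a fraction $a/b$ with $\deg b \leq 50\mu$ and $\deg(\alpha - a/b) \leq -n$. The binary forms $x_1^2 - \epsilon^{\pm 1} x_2^2$ are anisotropic over $\F_q(t)$, so a failure of (ii) would give such a fraction with $\deg b \leq 10\mu$. For large $n$ neither is possible. The error term in Theorem~\ref{th:count} is at most $C^n q^{1 - n/(300\tau)}$, which is $O(q^{-n/(400\tau)})$ once $q \geq C^{1200\tau}$. The last assertion follows by comparing consecutive values of $m$.
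\end{proof}

\end{document}
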